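# Extremal Szemerédi–Trotter configurations come from number fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for every $c>0$ there is a real number field $K$ with the following property. If $n$ is large and $n$ points and $n$ lines in the real plane have at least $cn^{4/3}$ incidences, then after a projective transformation $\Omega(c^4n^{4/3})$ of these incidences are between points and lines defined over $K$. We also prove a rigidity theorem with polynomial bounds, which forces algebraic coordinates already at $n^{4/3-\delta}$ incidences.

## 1. Introduction

A *flag* is an incident point–line pair $(p,\ell)$ in the real projective plane. A *configuration* is a finite set $E$ of flags, and $P(E)$, $L(E)$ denote its sets of points and lines. The Szemerédi–Trotter theorem [ST] gives an absolute constant $C_0\ge1$ such that

$$|E|\le C_0\big((|P(E)||L(E)|)^{2/3}+|P(E)|+|L(E)|\big).\tag{1}$$

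The *inverse problem* asks which configurations attain the first term up to a constant factor.

### Previous results

The classical examples of Erdős and Elekes are integer grids. Guth and Silier [GS] found examples over quadratic fields, and observed that their construction fails if the square root is replaced by a transcendental number. Currier [C1, C2] found examples over every number field, and raised the problem of finding any essentially different construction.

In the converse direction, Solymosi [So] showed that extremal configurations contain large sets of points in general position that are pairwise joined by lines of the configuration. There are structure theorems for point sets assumed to be Cartesian products or lattices [SS, DSS]. For arbitrary point sets, Katz and Silier [KS] showed that about $n^{1/3}$ parameters encode an extremal configuration. Currier, Solymosi and Yu [CSY], using [DGOS], proved that a configuration with $cn^{4/3}$ incidences has a subconfiguration of positive proportion with $O_c(1)$ degrees of freedom.

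These results leave open whether extremal configurations must come from number fields at all. They do not exclude continuous families of examples, or coordinates of unbounded degree. We settle this question.

### New results

For a field $K\subset\mathbb R$, a *$K$-plane* is the image, under a real projective transformation, of the points and lines defined over $K$. A flag lies in a $K$-plane if both its point and its line do.

**Theorem 1.** *For all $\varepsilon,\gamma\in(0,1)$ there are a real number field $K$ and a number $M_0$ with the following property. Consider any $m$ points and $n$ lines in the real plane such that*

$$M:=(mn)^{2/3}\ge M_0,\qquad m,n\le M^{1-\gamma}.$$

*Then all but at most $\varepsilon M$ of their incidences lie in a union of $O(\varepsilon^{-3})$ $K$-planes. The implied constant is absolute.*

The field depends neither on the configuration nor on its size. The statement in the abstract is the case $m=n$, $\gamma=1/4$, $\varepsilon=\min(c,1)/2$. Section 7 shows that the bound $O(\varepsilon^{-3})$ is optimal and that every real number field is needed as $\varepsilon\to0$.

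To state the second result, represent points and lines by nonzero vectors in $\mathbb R^3$, so that incidence means $p\cdot\ell=0$. A *flex* of $E$ (an infinitesimal motion, compare [B+]) assigns vectors $\dot p,\dot\ell\in\mathbb R^3$ to its points and lines so that

$$\dot p\cdot\ell+p\cdot\dot\ell=0\qquad\text{for all }(p,\ell)\in E.\tag{2}$$

It is *trivial on* $E'\subset E$ if there is a $3\times3$ matrix $A$ such that $\dot p\in Ap+\mathbb Rp$ and $\dot\ell\in-A^T\ell+\mathbb R\ell$ for all $(p,\ell)\in E'$. We call $E'$ *rigid in $E$* if every flex of $E$ is trivial on $E'$ and $P(E')$ contains four points in general position. This notion is projectively invariant and does not depend on the representing vectors.

**Theorem 2.** *There is an absolute constant $C$ with the following property. Let $H\ge2$, and let $E$ be a nonempty configuration with*

$$|E|\ge H^{-1}(|P(E)||L(E)|)^{2/3},\qquad |E|\ge H^C(|P(E)|+|L(E)|).$$

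*Then some $E'\subset E$ with $|E'|\ge H^{-C}|E|$ is rigid in $E$.*

So four points pin down a large part of the configuration under all motions of the whole. By Lemma 4 below, a rigid part lies in a $K$-plane for some real number field $K$. Taking $H=n^\delta$ gives the following.

**Corollary.** *Let $0<\delta<1/(3C+3)$ and let $n$ be large. If $n$ points and $n$ lines have at least $n^{4/3-\delta}$ incidences, then after a projective transformation at least $n^{4/3-(C+1)\delta}$ of these are between points and lines with algebraic coordinates.*

Theorem 1 settles the field-of-definition part of the inverse problem. A complete classification would also require bounds on the heights of the coordinates, which we do not prove.

### Method

We use the strategy that Pach, Raz and Solymosi [PRS] proposed for unit distances. They partition the plane and then the dual plane to cut an extremal configuration into very small dense pieces. They then look for a rigid part in each piece, and use the fact that small rigid frameworks have few possible shapes. In their paper the rigidity step is a conjecture.

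For points and lines we prove the rigidity step by a variational argument (Sections 2 and 3). The finitely many shapes then generate the field $K$ (Section 4). Finally, we run the two-step partition at many scales and glue the small pieces together (Sections 5 and 6).

We will use two elementary facts and their duals.

**(F1)** At most $|P(E)|+|L(E)|$ flags of $E$ have their point on a given line. A point set with no four points in general position lies in the union of a line and a point. Hence at most $2(|P(E)|+|L(E)|)$ flags have their point in such a set.

**(F2)** Two $K$-planes that share four points in general position are equal. Indeed, a projective map taking one $K$-rational frame to another is defined over $K$.

## 2. A variational lemma

Call a pair of random variables $(X,Y)$ *hypercontractive* if

$$\mathbb E[F(X)G(Y)]\le\|F(X)\|_{3/2}\,\|G(Y)\|_{3/2}\tag{3}$$

for all measurable $F,G\ge0$. It is essential that the constant is exactly $1$.

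For a matrix $A$ and unit vectors $p,\ell$, write

$$A_p=(I-pp^T)Ap,\qquad A_\ell=-(I-\ell\ell^T)A^T\ell .$$

If $p\cdot\ell=0$, then $(A_p,A_\ell)$ satisfies (2). We give matrices the Frobenius inner product and norm.

**Lemma 3.** *Let $(X,Y)$ be hypercontractive. Let $p=p(X)$ and $\ell=\ell(Y)$ be unit vectors in $\mathbb R^3$ with $p\cdot\ell=0$ almost surely and $\mathbb E\,pp^T=I/3$.*

*(i) We have $\mathbb E[\ell\ell^T\mid X]=\frac12(I-pp^T)$ and $\mathbb E[pp^T\mid Y]=\frac12(I-\ell\ell^T)$.*

*(ii) Suppose that $\dot p=\dot p(X)\perp p$ and $\dot\ell=\dot\ell(Y)\perp\ell$ have finite fourth moments and satisfy (2) almost surely. Then there is a constant matrix $A$ with $\dot p=A_p$ and $\dot\ell=A_\ell$ almost surely.*

**Proof.** Let $u=u(X)$ and $v=v(Y)$ be real, with mean zero and finite fourth moments. Uniformly for $z\in\mathbb R$,

$$|1+z|^{3/2}=1+\tfrac32z+\tfrac38z^2-\tfrac1{16}z^3+O(z^4).$$

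Hence, as $s\to0$,

$$\|1+su\|_{3/2}=1+\tfrac{s^2}4\mathbb Eu^2-\tfrac{s^3}{24}\mathbb Eu^3+O(s^4).$$

By (3), $1+s^2\,\mathbb Euv\le\|1+su\|_{3/2}\|1+sv\|_{3/2}$. Put

$$q(u,v)=\mathbb Eu^2+\mathbb Ev^2-4\,\mathbb Euv.$$

We obtain, for both signs of $s$,

$$0\le\tfrac{s^2}4\,q(u,v)-\tfrac{s^3}{24}(\mathbb Eu^3+\mathbb Ev^3)+O(s^4).\tag{4}$$

Thus $q$ is positive semidefinite. This much is the classical bound on maximal correlation from hypercontractivity [AG]. We also need the cubic term.

Call $(u,v)$ *tight* if $q(u,v)=0$. Tight pairs form a vector space and are $q$-orthogonal to all pairs. Therefore a tight pair satisfies

$$\mathbb E[v\mid X]=u/2,\qquad \mathbb E[u\mid Y]=v/2.\tag{5}$$

By (4), it also satisfies $\mathbb Eu^3+\mathbb Ev^3=0$. Polarizing, any three tight pairs satisfy

$$\mathbb E[u_1u_2u_3]+\mathbb E[v_1v_2v_3]=0.\tag{6}$$

*Proof of (i).* Put $B=\mathbb E\,\ell\ell^T$, $U=pp^T-I/3$ and $V=B-\ell\ell^T$. Both $U$ and $V$ have mean zero, and

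$$\mathbb E|U|^2=\tfrac23,\qquad \mathbb E|V|^2=\tfrac23-|B-I/3|^2,\qquad \mathbb E\langle U,V\rangle=\tfrac13.$$

So $\sum_{j,k}q(U_{jk},V_{jk})=-|B-I/3|^2$. It follows that $B=I/3$ and that every pair $(U_{jk},V_{jk})$ is tight. Now (5) gives (i).

*Proof of (ii).* Choose $A$ minimizing $\mathbb E|\dot p-A_p|^2$, and subtract $(A_p,A_\ell)$ from $(\dot p,\dot\ell)$. Then $\mathbb E[\dot p\cdot A'p]=0$ for every matrix $A'$, so $\mathbb E\,\dot p\,p^T=0$. We must show that $\dot p=\dot\ell=0$.

Put

$$\Phi=\dot p\,p^T,\qquad \Psi=-\ell\,\dot\ell^T,\qquad z=\dot p\cdot\ell=-p\cdot\dot\ell.$$

Then $\langle\Phi,\Psi\rangle=z^2$. By (i),

$$\mathbb E|\Phi|^2=\mathbb E|\dot p|^2=2\,\mathbb Ez^2,\qquad \mathbb E|\Psi|^2=\mathbb E|\dot\ell|^2=2\,\mathbb Ez^2.$$

Since $\mathbb E\Phi=0$, this gives

$$\sum_{i,j}q(\Phi_{ij},\Psi_{ij}-\mathbb E\Psi_{ij})=-|\mathbb E\Psi|^2.$$

Hence $\mathbb E\Psi=0$ and every pair $(\Phi_{ij},\Psi_{ij})$ is tight.

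Apply (6) to $(\Phi_{ij},\Psi_{ij})$, $(\Phi_{ik},\Psi_{ik})$ and $(U_{jk},V_{jk})$, and sum over $i,j,k$. We have $\Phi^T\Phi=|\dot p|^2pp^T$, $\Psi^T\Psi=\dot\ell\dot\ell^T$ and $V=I/3-\ell\ell^T$. Therefore

$$0=\mathbb E\langle\Phi^T\Phi,U\rangle+\mathbb E\langle\Psi^T\Psi,V\rangle=\tfrac23\,\mathbb E|\dot p|^2+\tfrac13\,\mathbb E|\dot\ell|^2 .$$

So both velocities vanish. ∎

## 3. Proof of Theorem 2

It suffices to prove the theorem without the requirement of four points in general position. Indeed, increasing $C$ by $2$ in the hypothesis then gives $|E'|\ge4(|P(E)|+|L(E)|)$, and (F1) supplies the four points.

Suppose this weaker statement fails for every $C=j\in\mathbb N$. Take a counterexample $E,H$ for each $j$, and write $P=P(E)$, $L=L(E)$ and $R=H^j$. We suppress the index $j$, and $o(1)$ refers to $j\to\infty$. Thus

$$R\to\infty,\qquad H=R^{o(1)},\qquad |P|+|L|\le|E|/R.$$

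For each $E'\subset E$ with $|E'|\ge|E|/R$, the flexes that are trivial on $E'$ form a proper subspace of the space of flexes. A real vector space is not a finite union of proper subspaces. So we can fix one flex that is trivial on no such $E'$.

### Step 1. Optimal weights

For $f:P\to[0,\infty)$ and $g:L\to[0,\infty)$, put

$$\mathcal I(f,g)=\frac1{|E|}\sum_{(p,\ell)\in E}f(p)g(\ell).$$

For $\Lambda\ge1$, let $Q(\Lambda)$ be the maximum of $\mathcal I(f,g)$ subject to

$$f,g\le\Lambda,\qquad \sum_Pf^{3/2}\le|P|,\qquad\sum_Lg^{3/2}\le|L|.$$

The function $Q$ is nondecreasing and $Q(1)=1$.

For indicator functions of sets of densities $\alpha$ and $\beta$, (1) gives $\mathcal I\le C_0H(\alpha\beta)^{2/3}+C_0/R$. For admissible $f$, the set $\{f>s\}$ has density at most $\min(1,s^{-3/2})$, and likewise for $g$. Integrating over level sets gives

$$Q(\Lambda)\le C_0H(1+\log\Lambda)^2+C_0\Lambda^2/R.$$

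In particular $Q(R^{1/4})=R^{o(1)}$.

Let $h\to\infty$ so slowly that $N=\lfloor\log R/(4\log h)\rfloor$ tends to infinity and $\log Q(R^{1/4})=o(N)$. By pigeonhole, some $\Lambda\in\{1,h,\dots,h^{N-1}\}$ satisfies

$$Q(h\Lambda)\le(1+o(1))\,Q(\Lambda).$$

Let $f,g$ attain $Q(\Lambda)$. Define a probability measure $\pi$ on $E$ by

$$\pi(p,\ell)=\frac{f(p)g(\ell)}{Q(\Lambda)|E|}\le\frac{R^{1/2}}{|E|}.\tag{7}$$

We claim that, uniformly for $F:P\to[0,1]$ and $G:L\to[0,1]$,

$$\mathbb E_\pi[FG]\le\|F\|_{L^{3/2}(\pi)}\|G\|_{L^{3/2}(\pi)}+o(1).\tag{8}$$

Let $\mu=f^{3/2}/|P|$ and $\nu=g^{3/2}/|L|$. These are measures of mass at most $1$. The functions

$$\frac{fF}{\|F\|_{L^{3/2}(\mu)}+1/h},\qquad \frac{gG}{\|G\|_{L^{3/2}(\nu)}+1/h}$$

are admissible for $Q(h\Lambda)$. Hence

$$\mathbb E_\pi[FG]\le\|F\|_{L^{3/2}(\mu)}\|G\|_{L^{3/2}(\nu)}+o(1).\tag{9}$$

Apply (9) with $G=1$ and $F=1-s\phi$, where $\phi:P\to[0,1]$ and $0<s<1$. This gives

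$$1-s\,\mathbb E_\pi\phi\le1-s\int\phi\,d\mu+O(s^2)+o(1).$$

Letting $s\to0$ slowly, we get $\int\phi\,d\mu\le\mathbb E_\pi\phi+o(1)$ uniformly in $\phi$. The same holds for $\nu$. Applying these bounds to $F^{3/2}$ and $G^{3/2}$ in (9) proves (8).

### Step 2. Choice of coordinates

We put the points in radial isotropic position, as in Forster [Fo]. By (F1) and (7), the point of a $\pi$-random flag lies on any given line with probability at most $R^{-1/2}$, which is less than $1/4$ for large $j$.

The function $T\mapsto\mathbb E_\pi\log|Tp|$ attains a minimum on $SL_3(\mathbb R)$. To see this, suppose $\|T_i\|\to\infty$ and $T_i/\|T_i\|\to T_\infty$. With probability at least $3/4$ we have $p\notin\ker T_\infty$, and then $\log|T_ip|\ge\log\|T_i\|-O(1)$. For every $p$ we have $|T_ip|\ge\|T_i\|^{-2}|p|$. So the function tends to infinity along the sequence.

Apply a minimizing $T$ to the configuration and its flex, and rescale the representing vectors to unit length. Minimality gives $\mathbb E_\pi[p\cdot Ap]=0$ for every traceless $A$. That is,

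$$\mathbb E_\pi\,pp^T=I/3.\tag{10}$$

### Step 3. Normalizing the flex

Subtracting multiples of $p$ and $\ell$, assume $\dot p\perp p$ and $\dot\ell\perp\ell$. For a matrix $A$, define a function on flags by

$$\Delta_A=|\dot p-A_p|+|\dot\ell-A_\ell|.$$

Minimize $\max_{E'}\Delta_A$ over all $A$ and all $E'$ with $\pi(E')\ge0.99$. There are finitely many such $E'$, and for each we are taking the distance to a linear subspace. So the minimum is attained. It is positive, because (7) gives $|E'|\ge|E|/R$.

Subtract the minimizing trivial flex and rescale so that the minimum is $1$. Then

$$\pi(\Delta_0\le1)\ge0.99,\qquad \pi(\Delta_A<1)\le0.99\ \text{ for every }A.\tag{11}$$

### Step 4. Passing to the limit

Write $\dot p=\sigma\xi$ and $\dot\ell=\tau\zeta$, where $\sigma,\tau\ge0$ and $\xi\perp p$, $\zeta\perp\ell$ are unit vectors. The variables $X=(p,\xi,\sigma)$ and $Y=(\ell,\zeta,\tau)$ depend only on the point and only on the line, respectively. They take values in the compact space $S^2\times S^2\times[0,\infty]$. Pass to a subsequence along which their joint law converges weakly. From now on $(X,Y)$ has the limit law.

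The orthogonality relations and (10) pass to the limit. By (8), inequality (3) holds for continuous functions with values in $[0,1]$. By approximation, scaling and monotone convergence, it holds in general. So Lemma 3(i) applies.

We next bound the tails of $\sigma$ and $\tau$. By Lemma 3(i), $\mathbb E[(\xi\cdot\ell)^2\mid X]=1/2$, and therefore

$$\Pr(|\xi\cdot\ell|>1/2\mid X)\ge1/3.$$

For $s>0$, the event $\{|\xi\cdot\ell|>1/2,\ \sigma>3s,\ \tau<3s/2\}$ is open. By (2) it has probability zero before the limit, and hence also in the limit. Using (3), we get

$$\tfrac13\Pr(\sigma>3s)\le\Pr(\sigma>3s,\ \tau>s)\le\Pr(\sigma>3s)^{2/3}\Pr(\tau>s)^{2/3}.$$

The same holds with $\sigma$ and $\tau$ exchanged. So $\rho(s)=\max\{\Pr(\sigma>s),\Pr(\tau>s)\}$ satisfies

$$\rho(3s)\le27\rho(s)^2.$$

By (11), $\rho(1)\le0.01$. Hence $27\rho(3^i)\le0.27^{2^i}$ for all $i\ge0$. Thus $\sigma$ and $\tau$ are almost surely finite and have finite moments of all orders.

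The event that $\sigma,\tau$ are finite and (2) fails is open, so it is null. Lemma 3(ii) now gives a matrix $A$ with $\Delta_A=0$ almost surely. But the event $\{\sigma,\tau<\infty,\ \Delta_A<1\}$ is open, so by (11) its probability is at most $0.99$. This contradiction proves Theorem 2. ∎

## 4. Small rigid pieces have finitely many shapes

**Lemma 4.** *For every $N$ there is a real number field $K_N$ such that, whenever $|E|\le N$ and $E'$ is rigid in $E$, the set $E'$ lies in a $K_N$-plane.*

**Proof.** Send four points of $P(E')$ in general position to $e_1,e_2,e_3,e_1+e_2+e_3$. Scale every other point or line vector so that one chosen coordinate equals $1$. Record the incidence graph $E$, its subset $E'$, the four points and the chosen coordinates. There are finitely many possible records.

Fix a record. Let $W$ be the set of all assignments of vectors to its vertices such that

- the normalizations and the recorded incidences hold, and
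- every solution of (2) is trivial on $E'$.

By the Tarski–Seidenberg theorem, $W$ is semialgebraic over $\mathbb Q$. Let $z:W\to\mathbb R$ be a coordinate of a point or line of $E'$. We claim that $z(W)$ is finite.

Otherwise $z(W)$ contains an interval. Semialgebraic maps have semialgebraic sections over their images, and semialgebraic functions of one variable are piecewise $C^1$ (see [vdD]). So there is a $C^1$ curve in $W$ along which $\dot z=1$. Its derivative solves (2), and hence is given on $E'$ by a matrix $A$.

The four fixed points are eigenvectors of $A$, so $A$ is scalar. Thus $\dot p\in\mathbb Rp$ and $\dot\ell\in\mathbb R\ell$ on $E'$. One coordinate of each vector is constantly $1$, so these derivatives vanish. This contradicts $\dot z=1$.

A finite subset of $\mathbb R$ that is semialgebraic over $\mathbb Q$ consists of algebraic numbers. Let $K_N$ be generated by the sets $z(W)$, over all records and all $z$. ∎

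## 5. The two-step partition

In this section and the next, $E$ is the set of all incidences in Theorem 1, and implied constants are absolute. Define $a,b$ by

$$n=M^{1-a},\qquad m=M^{1-b}.$$

Then $a+b=1/2$ and $a,b\ge\gamma$. By (1), $|E|=O(M)$.

After a projective transformation, all points lie in $\mathbb R^2$ and all lines have the form $y=ux+v$. The *dual point* of such a line is $(u,v)$. Order the flags on each line by $x$-coordinate, and the flags at each point by slope.

Consider a partition of a subset of $E$. A *line run* is a maximal sequence of consecutive flags of that subset on one line, all in the same part. *Point runs* are defined dually. The number of runs of either kind does not increase when flags are deleted, and it is subadditive under common refinement.

We use the polynomial partitioning theorem of Guth and Katz [GK]. For a finite set $Z\subset\mathbb R^2$ and $r\ge1$, there is an algebraic curve of degree $O(r)$ whose complement has $O(r^2)$ components (*cells*), each containing at most $|Z|/r^2$ points of $Z$.

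For any configuration $D$ and any curve of degree $d$, the number of flags of $D$ whose point is on the curve is at most

$$d\,|L(D)|+|P(D)|+d^2.\tag{12}$$

Indeed, the curve contains at most $d$ lines, and it meets every other line at most $d$ times.

**Lemma 5.** *Let $1\le S\le M$. After deleting $O(MS^{-\gamma})$ flags, we can partition $E$ into parts of size at most $2S$, with $O(MS^{-a})$ line runs and $O(MS^{-b})$ point runs.*

**Proof.** Put $r=(M/S)^a$ and $\lambda=S^{1-a}$. Then $nr=MS^{-a}$ and $r^2\le m\le MS^{-b}$.

*First partition.* Partition the points with parameter $r$, and delete the flags whose point is on the curve. By (12), this deletes $O(MS^{-\gamma})$ flags.

For each cell $B$ that still contains a flag, let $P_B$ and $L_B$ be the points and lines of its flags. Each remaining line is cut by the curve into $O(r)$ intervals. So there are $O(nr)$ line runs, and $\sum_B|L_B|=O(nr)$.

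*Second partition.* For each $B$, partition the dual points of $L_B$ with parameter

$$d_B=\max\{1,(|L_B|/\lambda)^{1/2}\}.$$

Each dual cell contains at most $\lambda$ of them. By Cauchy–Schwarz, $\sum_B|L_B|^{1/2}=O((nr^3)^{1/2})$. Since $n/(r\lambda)=(M/S)^{2b}$, we get

$$\sum_B|P_B|\,d_B\le m+\frac{m}{r^2\lambda^{1/2}}\sum_B|L_B|^{1/2}=O(MS^{-b}).$$

In each $B$, delete the flags whose line has its dual point on the second curve. By the dual of (12) and the bound $d_B^2\le|L_B|$, this deletes

$$O\Big(\sum_B\big(|P_B|d_B+|L_B|\big)\Big)=O(MS^{-\gamma})$$

flags. Group the remaining flags into *pieces* according to their cell and dual cell. This creates no new line runs. A point of $P_B$ has $O(d_B)$ point runs, so there are $O(MS^{-b})$ point runs in all.

*Splitting large pieces.* A piece has at most $\lambda$ lines, so each of its points carries at most $\lambda\le S$ of its flags. Scan its points from left to right, closing a group as soon as it carries at least $S$ flags. The groups have at most $2S$ flags each, and no point runs are created.

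A piece with $e$ flags is cut at most $e/S$ times, and each cut adds at most $\lambda$ line runs. In total this adds at most $\lambda|E|/S=O(MS^{-a})$ line runs. ∎

## 6. Proof of Theorem 1

For a configuration $D$ and a scale $S\ge1$, put

$$w_S(D)=S^b|P(D)|+S^a|L(D)|.$$

Writing $w=w_S(D)$, we have

$$(|P(D)||L(D)|)^{2/3}\le w^{4/3}S^{-1/3},\qquad |P(D)|+|L(D)|\le S^{-\gamma}w.\tag{13}$$

So (1) gives

$$|D|\le C_0\big((w/S)^{1/3}+S^{-\gamma}\big)w.\tag{14}$$

Considering which term in (14) is larger, we also get

$$|D|\le2C_0\big((|D|/S)^{1/4}+S^{-\gamma}\big)w.\tag{15}$$

### Nested partitions

Put $\eta=\gamma/8$. Let $S_*$ be an integer, sufficiently large in terms of $\varepsilon$ and $\gamma$. Set $M_0=S_*^2$, and let $K=K_N$ be the field of Lemma 4 with $N=2S_*^2$.

Working down from $M$, choose scales $S_0<\dots<S_J=M$ with

$$J\ge1,\qquad S_{i+1}=S_i^{1+\eta},\qquad S_*\le S_0<S_*^2.$$

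Write $w_i=w_{S_i}$. The sum $\sum_iS_i^{-\eta/4}$ tends to $0$ as $S_*\to\infty$, uniformly in $M$.

Apply Lemma 5 to $E$ at each scale $S_i$ with $i<J$. At scale $S_J$ use the partition with one part. Discard every flag deleted at any scale, which costs $O(M\sum_iS_i^{-\gamma})$ flags.

On the remaining flags, let $\mathcal D_i$ be the common refinement of the partitions at scales $S_i,\dots,S_J$. Then $\mathcal D_i$ refines $\mathcal D_{i+1}$. Its parts have size $O(S_i)$, and at most $2S_i$ if $i<J$.

For large $S_*$ we have $\sum_{j\ge i}S_j^{-a}\le2S_i^{-a}$, and likewise for $b$. So $\mathcal D_i$ has $O(MS_i^{-a})$ line runs and $O(MS_i^{-b})$ point runs. Each line or point of a part contributes at least one run. Hence, for an absolute constant $C_1\ge1$,

$$\sum_{D\in\mathcal D_i}w_i(D)\le C_1M.\tag{16}$$

We now discard further flags to obtain the following property, successively for $i=0,\dots,J$.

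> $(*_i)$ The remaining flags are partitioned into *blocks*. Each block lies in one part of $\mathcal D_i$, lies in a $K$-plane, and has at least $S_i^{1-\eta}$ flags.

### The smallest scale

Put $\theta=\varepsilon/(4C_1)$ and $H=2\theta^{-4/3}$. Let $D\in\mathcal D_0$, and suppose that $D'\subset D$ satisfies $|D'|\ge\theta w_0(D)$.

Then $w_0(D')\le|D'|/\theta$ and $|D'|\le2S_0$. For large $S_*$, (13) gives

$$(|P(D')||L(D')|)^{2/3}\le H|D'|,\qquad |P(D')|+|L(D')|\le H^{-C}|D'|.$$

Also (15) gives $|D'|\ge(\theta/(4C_0))^4S_0$. By Theorem 2, some subset that is rigid in $D'$ has at least

$$H^{-C}\big(\theta/(4C_0)\big)^4S_0\ge S_0^{1-\eta}$$

flags, again because $S_*$ is large. By Lemma 4 it lies in a $K$-plane.

Starting with $D'=D$, repeatedly remove such a subset and make it a block. Stop when fewer than $\theta w_0(D)$ flags are left, and discard them. By (16), at most $\varepsilon M/4$ flags are discarded in total. This gives $(*_0)$.

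### Gluing

Assume $(*_i)$ with $i<J$, and write $S=S_{i+1}$. A part $D\in\mathcal D_{i+1}$ contains $O(S_i^{2\eta})$ blocks. Choose a $K$-plane containing each of them, and merge the blocks in $D$ whose chosen planes are equal.

By (F2), two distinct chosen planes share no four points in general position, and no four lines in general position. By (F1), its dual and (13), at most $4S^{-\gamma}w_{i+1}(D)$ flags of $D$ use a point or a line common to the two planes.

Discard these flags, for every pair of distinct chosen planes in every $D$. By (16), the number discarded is

$$O(S_i^{4\eta}S^{-\gamma}M)=O(S^{-\gamma/2}M).$$

The blocks inside a given $D$ now have disjoint point sets and disjoint line sets. So their weights $w_{i+1}$ sum to at most $w_{i+1}(D)$. By (15) and (16), the blocks with fewer than $S^{1-\eta}$ flags contain $O(S^{-\eta/4}M)$ flags altogether. Discarding them gives $(*_{i+1})$.

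### The largest scale

So far we have discarded at most

$$\frac{\varepsilon M}4+O\Big(M\sum_iS_i^{-\eta/4}\Big)\le\frac{\varepsilon M}2$$

flags. Since $\mathcal D_J$ has only one part, the final blocks have disjoint point sets and disjoint line sets. Their weights $w_J$ therefore sum to at most $M^bm+M^an=2M$.

Put $\delta=(\varepsilon/(8C_0))^3$. By (14), the blocks of weight at most $\delta M$ contain at most

$$2C_0(\delta^{1/3}+M^{-\gamma})M\le\varepsilon M/2$$

flags. Discard them. At most $2/\delta=O(\varepsilon^{-3})$ blocks remain, and each lies in a $K$-plane. ∎

## 7. Sharpness

**The number of planes.** Fix $s$ and let $n$ be a large multiple of $s$. Take a rational configuration with $n/s$ points, $n/s$ lines and at least $c_0(n/s)^{4/3}$ flags, where $c_0>0$ is absolute. Form the union of its images under generic projective maps $g_1,\dots,g_s$.

For any real number field $K$, the planes $g_i\mathbb P^2(K)$ are distinct. By (F1) and (F2), any $K$-plane other than $g_i\mathbb P^2(K)$ contains only $O(n)$ flags of the $i$-th copy. For $\varepsilon=c_0s^{-1/3}/4$ we therefore need at least $s/2=\Omega(\varepsilon^{-3})$ planes.

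**The field.** Let $\alpha$ be a real algebraic integer of degree $d\ge2$, and let

$$A=\Big\{\sum_{i<d}a_i\alpha^i:\ a_i\in\mathbb Z,\ |a_i|\le T\Big\}.$$

Currier [C1] constructs $\Theta_\alpha(|A|^3)$ points and $\Theta_\alpha(|A|^3)$ lines such that, for every $x\in A$, each line contains one of the points with first coordinate $x$.

Suppose a $K$-plane contains a fixed positive proportion of these flags, and $T$ is large. Then on some line it contains the points above a positive proportion of $A$. By the multidimensional Szemerédi theorem [FK], these include the points above $x$, $x+h$, $x+2h$ and $x+\alpha h$ for some integer $h\ne0$. Their cross-ratio lies in $K$ and generates $\mathbb Q(\alpha)$.

Hence, for fixed $\gamma<1/4$, the field in Theorem 1 must contain any given real number field once $\varepsilon$ is small enough.
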